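# Strong approximation at the logarithmic rate for infinite memory processes and dynamical systems using coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the partial sums of a dependent sequence of random vectors with a Gaussian random walk, with error $O(\log n)$. This is the rate of Komlós, Major and Tusnády for independent variables, and it is optimal. We assume that exponentially tilted conditional expectations forget the past exponentially fast and that the covariance is non-degenerate. Neither stationarity nor regeneration is needed. The result covers locally stationary infinite memory processes, Hölder observables of expanding and hyperbolic maps, and products of random matrices. For real observables of such maps, the best previous rate known to us is $O(\log^2 n)$.

## 1. Introduction

Komlós, Major and Tusnády [16] coupled the partial sums of centred i.i.d. variables having an exponential moment with a Brownian motion, with an almost sure error $O(\log n)$. Zaitsev [22] treats independent vectors. It is a long-standing question whether this rate survives dependence.

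Merlevède and Rio [19] obtained it for bounded real functions of geometrically ergodic Harris chains, whose paths split into independent cycles. Infinite memory processes, merely contracting chains and deterministic systems have no such splitting in general, and the known rates are weaker. Gouëzel [10] reached $n^{1/4+\epsilon}$ for vector-valued observables under a spectral gap. Berkes, Liu and Wu [2] reached $o(n^{1/p})$ for functions of i.i.d. sequences with $p$ moments, and Karmakar and Wu [14] extended this to non-stationary vectors. For maps with exponential return time tails, Korepanov [17] proved $o(n^\epsilon)$, and Cuny, Dedecker, Korepanov and Merlevède [6] improved this to $O(\log^2 n)$ for real Hölder observables. To our knowledge, $O(\log n)$ was not known even for a general Hölder function of the doubling map.

We prove the rate $O(\log n)$ in any finite dimension, for stationary and non-stationary sequences. For infinite memory processes, we check our assumptions with the coupling method of Bardet, Doukhan and Wintenberger [1, Section 6]. They compare an infinite memory process, inside a window, with a version having another past and the same innovations, and let contraction erase the difference. We show that this forgetting persists under small complex exponential tilts. Our general argument takes such tilted forgetting as a hypothesis and, on windows of logarithmic length, turns it into exact independence. To do so we pass a single random vector, the *carry*, from one window to the next. Each window sum plus the incoming carry is rewritten as an independent smooth variable plus an outgoing carry, so that the errors telescope.

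Two further ingredients have known origins. Smoothing by independent noise goes back to Berkes and Philipp [3] and is central in [10]. There the added noise accumulates, whereas here it is reused. Our last step is the dyadic scheme of [16]. Götze and Zaitsev [9] showed that its error is small for smooth, almost Gaussian summands. Proposition 5.3 is a result of that kind, which we prove by another contraction coupling.

Section 2 introduces the assumptions, Section 3 states the results and Section 4 gives examples. The couplings are built in Section 5. Sections 6 and 7 contain the remaining proofs.

## 2. Preliminaries

### 2.1. Notation

- $|\cdot|$ is the Euclidean norm on $\mathbb C^d$, and $z\cdot x=\sum_j z_jx_j$, without conjugation. Symmetric matrices are compared as quadratic forms.
- The time set $\mathbb T$ is $\mathbb N$ or $\mathbb Z$. The vectors $X_k\in\mathbb R^d$ are adapted to a filtration $(\mathcal F_k)_{k\in\mathbb T}$. For $a\le b$,
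$$S_{a,b}=X_{a+1}+\dots+X_b,\qquad \varphi_{a,b}(z)=\mathbb E\big[e^{z\cdot S_{a,b}}\,\big|\,\mathcal F_a\big].$$
- We enlarge the probability space by *auxiliary* i.i.d. uniform variables, independent of the whole filtration.
- Holomorphic on a closed ball means holomorphic on a neighbourhood of it.
- The constants $C,c>0$ may change from line to line. They depend only on $d$ and on the constants in the assumptions.

### 2.2. Forgetting under exponential tilts

**Assumption (F).** *There are $r,K,\kappa>0$ and deterministic functions $\lambda_k$, holomorphic on $\{|z|\le r\}$ and real on $\mathbb R^d$, with $\lambda_k(0)=0$ and $|\lambda_k|\le K$, such that the following holds. For all $a\le b$ and $|z|\le r$, the variable $e^{z\cdot S_{a,b}}$ is integrable and*
$$\mathbb E\big|\varphi_{a,b+1}(z)-e^{\lambda_{b+1}(z)}\varphi_{a,b}(z)\big|\le Ke^{-\kappa(b-a)}.$$

Thus the effect of one more term on the conditional Laplace transform hardly depends on the remote past. Put $\mu_k=\nabla\lambda_k(0)$, $H_k=\nabla^2\lambda_k(0)$ and $\Lambda_{a,b}=\sum_{a<k\le b}\lambda_k$.

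**Assumption (ND).** *There is $\sigma>0$ such that $H_k\ge\sigma^2\,\mathrm{Id}$ for all $k$.*

**Lemma 2.1.** *Under (F), there is $r'>0$ such that, for $a\le b$, $m\ge1$ and $|z|\le r'$:*

1. $\mathbb Ee^{c|S_{a,b}|}\le Ce^{C(b-a)}$;
2. $\mathbb ES_{a,b}=\sum_{a<k\le b}\mu_k+O(1)$ *and* $\operatorname{Cov}S_{a,b}=\sum_{a<k\le b}H_k+O(1)$;
3. $\mathbb E|\varphi_{a,a+2m}(z)-e^{\Lambda_{a+m,a+2m}(z)}\varphi_{a,a+m}(z)|\le Ce^{-cm}$.

*Moreover, $(X_k-\mu_k)$ satisfies (F) with the functions $\lambda_k(z)-z\cdot\mu_k$ and other constants.*

In particular, when $\lambda_k$ does not depend on $k$, $H_k$ is the long-run covariance $\Sigma=\lim_n n^{-1}\operatorname{Cov}S_{0,n}$.

## 3. Strong approximation

**Theorem 3.1.** *Assume (F) and (ND). There is $C=C(d,r,K,\kappa,\sigma)$ such that, for all $a\in\mathbb T$, $n\ge2$ and $x\ge0$, there are independent vectors $Z_k\sim\mathcal N(0,H_k)$, $a<k\le a+n$, with*
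$$\mathbb P\Big(\max_{a<b\le a+n}\Big|S_{a,b}-\mathbb ES_{a,b}-\sum_{a<k\le b}Z_k\Big|>C(\log n+x)\Big)\le e^{-x}.$$
*The family $(Z_k)$ is independent of $\mathcal F_a$. It is measurable with respect to $\mathcal F_{a+n}$ and one auxiliary variable.*

**Theorem 3.2.** *Assume (F) and (ND). There are independent vectors $Z_k\sim\mathcal N(0,H_k)$ such that, almost surely,*
$$\limsup_{n\to\infty}\frac1{\log n}\Big|S_{0,n}-\mathbb ES_{0,n}-\sum_{0<k\le n}Z_k\Big|\le C.$$
*If $\mathbb T=\mathbb Z$, the same holds for the backward sums $S_{-n,0}$ and $\sum_{-n<k\le0}Z_k$.*

**Remark 3.1.** The rate is exact for every bounded sequence with $H_k=\Sigma>0$. On windows of length $\delta\log n$, the centred sums move by at most $C\delta\log n$. By the Erdős–Rényi law [8], the Gaussian walk moves by at least $c\sqrt\delta\log n$ on some such window before time $n$. Taking $\delta$ small shows that the upper limit is positive for every coupling.

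**Remark 3.2.** The coupling in Theorem 3.1 depends on $x$. In [16] and [19], one coupling serves for all $x$. We do not prove this stronger form.

## 4. Examples

### 4.1. Markov chains with a spectral gap

Let $(\zeta_k)$ be a Markov chain, possibly non-homogeneous, with its natural filtration. Let $X_k=f_k(\zeta_k)$, and set
$$P_{k,z}h(x)=\mathbb E\big[e^{z\cdot X_k}h(\zeta_k)\,\big|\,\zeta_{k-1}=x\big].$$

**Assumption (G).** *There are $r,K,\kappa>0$ and a complex Banach space $\mathcal B$ of functions, containing the constants, such that for all $k$, $a\le b$ and $h\in\mathcal B$:*

1. $\mathbb E|h(\zeta_k)|\le K\|h\|$;
2. *$z\mapsto P_{k,z}$ is holomorphic from $\{|z|\le r\}$ to the operators on $\mathcal B$, and $\|P_{k,z}\|\le K$;*
3. $\|P_{a+1,0}\cdots P_{b,0}h-\mathbb Eh(\zeta_b)\|\le Ke^{-\kappa(b-a)}\|h\|$.

**Proposition 4.1.** *Assume (G). If $\mathbb T=\mathbb N$, then (F) holds with $H_k=\operatorname{Cov}S_{0,k}-\operatorname{Cov}S_{0,k-1}$. If the chain is stationary and $f_k=f$, then (F) holds on $\mathbb N$ or $\mathbb Z$ with $H_k=\Sigma$.*

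The stationary case is the Nagaev–Guivarc'h method [13]. For non-homogeneous perturbation results of this type, see [11].

### 4.2. Locally stationary infinite memory processes

Fix $q_0\in(0,1)$. Let $E$ be the space of real sequences with $|x|_*=\sum_{j\ge1}q_0^j|x_j|<\infty$. As in [1], consider
$$Y_t=F_{\theta^*(t/n)}\big((Y_{t-j})_{j\ge1},\varepsilon_t\big),\quad 1\le t\le n,\qquad Y_t=0\ \text{ for }t\le0,$$
where the $\varepsilon_t$ are i.i.d. and $\theta^*$ maps $[0,1]$ into a subset $\Theta$ of a Euclidean space.

**Assumption (A).** *There are $0\le b_j\le Kq_0^j$ with $\sum_jb_j<1$ such that, for $\theta,\theta'\in\Theta$ and $x,y\in E$, we have $\mathbb E|F_\theta(0,\varepsilon_0)|\le K$ and*
$$\mathbb E|F_\theta(x,\varepsilon_0)-F_{\theta'}(y,\varepsilon_0)|\le\sum_jb_j|x_j-y_j|+K|\theta-\theta'|(1+|y|_*).$$

For each $u$, the recursion with the frozen parameter $\theta^*(u)$ has a stationary solution $\widetilde Y(u)$ in $L^1$ [7]. Let $f:E\to\mathbb R^d$ be bounded and Lipschitz, and put $X_t=f(Y_t,Y_{t-1},\dots)$. Define $\widetilde X_t(u)$ in the same way from $\widetilde Y(u)$, and let $\Sigma(u)$ be its long-run covariance.

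**Corollary 4.1.** *Assume (A). Suppose that $\theta^*$ is Hölder of order $\rho>1/2$ and that $\Sigma(u)\ge\sigma^2\mathrm{Id}$ for all $u$. For $n\ge2$ and $x\ge0$, there are i.i.d. standard Gaussian vectors $Z'_t$ such that*
$$\mathbb P\Big(\max_{k\le n}\Big|\sum_{t\le k}\big(X_t-\mathbb EX_t-\Sigma(t/n)^{1/2}Z'_t\big)\Big|>C(\log n+x)\Big)\le e^{-x},$$
*where $C$ does not depend on $n$ or $x$. Theorem 3.2 applies to each stationary sequence $\widetilde X(u)$.*

This covers bounded Lipschitz functionals of contracting time-varying autoregressions, and of squared ARCH($\infty$) processes, with exponentially decaying coefficients. The innovations need no density.

### 4.3. Dynamical systems and random matrices

**Corollary 4.2.** *Let $T$ preserve a probability $\nu$ on a standard Borel space, with transfer operator $\mathcal L$, and let $f$ be $\mathbb R^d$-valued. Let $\mathcal B\ni1$ be a Banach space continuously embedded in $L^1(\nu)$. Suppose that*
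$$\Big\|\mathcal L^nh-\int h\,d\nu\Big\|\le Ke^{-\kappa n}\|h\|,$$
*and that $z\mapsto\mathcal L(e^{z\cdot f}\,\cdot)$ is holomorphic near $0$ as an operator on $\mathcal B$. If the long-run covariance $\Sigma$ of $(f\circ T^j)$ is positive definite, there is a Brownian motion $B$ with covariance $\Sigma$, on an extension of the space, such that*
$$\sum_{j<n}f\circ T^j-n\int f\,d\nu-B_n=O(\log n)\quad\text{a.s.}$$

The two operator hypotheses are classical for Hölder observables of mixing expanding maps and subshifts of finite type with Hölder Gibbs measures [5, 13]. They also hold on the quotient of a mixing Young tower with exponential tails [20, 21]. For hyperbolic maps, a Hölder observable differs by a bounded coboundary from one on the expanding quotient [5, 18], and this does not change the rate. So, whenever $\Sigma>0$, the conclusion holds for mixing Axiom A diffeomorphisms with such measures, and for the collision map of finite horizon dispersing billiards.

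Now let $A_n=g_n\cdots g_1$ be a product of i.i.d. invertible matrices. Assume that $\max(\|g_1\|,\|g_1^{-1}\|)$ has a moment of some positive order, and that the support generates a strongly irreducible and proximal semigroup. By Le Page's theorem [4, Chapter V], the stationary chain on projective space and its norm cocycle satisfy (G) on a Hölder space. The cocycle differs from $\log\|A_n\|$ by an almost surely bounded amount [4, Chapter III]. When the asymptotic variance is positive, Theorem 3.2 therefore gives the rate $O(\log n)$ for $\log\|A_n\|$.

## 5. Coupling constructions

Throughout this section we assume (F) and (ND). By Lemma 2.1, we may suppose that $\mu_k=0$ and that item 3 of that lemma holds for $|z|\le r$.

### 5.1. Smooth laws with prescribed cumulants

Call $\Lambda$ *$N$-admissible* if it is holomorphic on $\{|z|\le r\}$, real on $\mathbb R^d$, and
$$\Lambda(0)=0,\quad\nabla\Lambda(0)=0,\quad|\Lambda|\le KN,\quad v:=\nabla^2\Lambda(0)\ge\sigma^2N\,\mathrm{Id}.$$
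Thus $\Lambda_{a,a+N}$ is $N$-admissible. Cauchy's estimates bound the second and third derivatives of $\Lambda$ by $CN$ on $\{|z|\le r/2\}$.

Fix $\vartheta_0\le1/2$ with $(1-\vartheta_0)^{-d/2}\le5/4$. Then fix $r_1\le r/8$, independent of $\Lambda$ and $N$, such that $\|\nabla^2\Lambda(z)-v\|\le\vartheta_0\sigma^2N$ for $|z|\le3r_1$. Taylor's formula gives, for complex $|z|\le r_1$ and real $|t|\le2r_1$,
$$\Lambda(z+it)-\Lambda(z)-it\cdot\nabla\Lambda(z)=-\tfrac12(1+\vartheta)\,t\cdot vt,\qquad|\vartheta|\le\vartheta_0.\tag{5.1}$$

We will also use the following implication, for functions $g$ on $\mathbb R^d$:
$$\|g\|_\infty\le Ce^{-cN}\ \text{ and }\ \sup_{R\ge1}R\int_{|x|>R}|g|\le CN^{d+1}\quad\Longrightarrow\quad\|g\|_1\le C'e^{-c'N}.\tag{5.2}$$
It follows by splitting the integral at $R=e^{cN/(d+1)}$. The same argument applies to random $g$, with expectations in front of the norms and integrals.

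**Lemma 5.1.** *Let $\tau>0$ be small. For $N\ge N_0(\tau)$, each $N$-admissible $\Lambda$ determines a probability density*
$$p_\Lambda(x)\propto\exp\big(-\tfrac12x\cdot v^{-1}x-h(x)\big)$$
*with the following properties, in which the constants may depend on $\tau$.*

1. $\|\nabla^2h\|\le\tau/N$ *and* $|\nabla h(x)|\le C(1+|x|^2/N)/N$. *Also* $\int|x|p_\Lambda\le C\sqrt N$.
2. *For real $|t|\le r_1$, $\ \big|\int e^{it\cdot x}p_\Lambda(x)dx-e^{\Lambda(it)}\big|\le Ce^{-cN}$.*
3. *If $\Lambda_1,\Lambda_2$ are $N$-admissible, then $\|p_{\Lambda_1}*p_{\Lambda_2}-p_{\Lambda_1+\Lambda_2}\|_1\le Ce^{-cN}$.*

*Proof.* **Construction.** Let $c_v=(2\pi)^{d/2}(\det v)^{1/2}$, and for complex $|z|<r_1$ put
$$A(z)=(2\pi)^{-d}\int_{|t|\le r_1}e^{\Lambda(z+it)-\Lambda(z)-it\cdot\nabla\Lambda(z)}dt.$$
By (5.1), $|c_vA-1|\le(1-\vartheta_0)^{-d/2}-1+Ce^{-cN}\le1/2$ for large $N$. Hence $L=\log(c_vA)$ is holomorphic, bounded by $1$ and real on $\mathbb R^d$. Its first two derivatives are $O(1)$ on $\{|z|\le r_1/2\}$.

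Let $\delta\le\sigma^2r_1/100$. For real $|x|\le2\delta N$, strong convexity gives a unique real $z=z(x)$ in the ball of radius $r_1$ with $\nabla\Lambda(z)=x$. It satisfies $|z|\le2|x|/(\sigma^2N)$. Its first derivative is $(\nabla^2\Lambda(z))^{-1}=O(1/N)$, and its second derivative is $O(N^{-2})$. Set
$$\Psi(x)=z\cdot x-\Lambda(z)-L(z),\qquad h_0(x)=\Psi(x)-\Psi(0)-\tfrac12x\cdot v^{-1}x.$$
Since $\nabla\Psi=z-\nabla(L\circ z)$, we get
$$h_0(0)=0,\qquad|\nabla h_0(0)|\le C/N,\qquad\|\nabla^2h_0(x)\|\le C(1+|x|)/N^2,$$
with $C$ independent of $\delta$.

Let $0\le\chi\le1$ be smooth and radial, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Put $h(x)=\chi(x/(\delta N))h_0(x)$. Integrating the bounds above gives the bound on $\nabla h$ in item 1, together with
$$\|\nabla^2h\|\le C\delta/N+C/(\delta N^2).$$
This is at most $\tau/N$ if we take $\delta$ small and then $N$ large. Define
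$$\tilde p(x)=c_v^{-1}\exp\big(-\Psi(0)-\tfrac12x\cdot v^{-1}x-h(x)\big),\qquad p_\Lambda=\tilde p\Big/\!\int\tilde p.$$
For small $\tau$, we have $\tilde p(x)\le CN^{-d/2}e^{-c|x|^2/N}$.

**Comparison with a Fourier integral.** For real $|y|\le r_1$, put
$$\psi_y(x)=(2\pi)^{-d}\int_{|t|\le r_1}e^{\Lambda(y+it)-(y+it)\cdot x}dt.$$
Suppose that $\Lambda(y)\le y\cdot x$. By convexity, $\Lambda(sy)\le sy\cdot x$ for $0\le s\le1$. The derivative of the integrand of $\psi_{sy}(x)$ in $s$ equals $-iy\cdot\nabla_t$ of that integrand. The divergence theorem turns $\partial_s\psi_{sy}(x)$ into an integral over $|t|=r_1$. There, by (5.1), the integrand has modulus at most $e^{-\sigma^2Nr_1^2/4}$. Therefore
$$|\psi_y(x)-\psi_0(x)|\le Ce^{-cN}.$$

For $|x|\le\delta N$, take $y=z(x)$, which minimizes $\Lambda(y)-y\cdot x$. Then $\psi_y(x)=\tilde p(x)$. For $|x|>\delta N$, take $y=\delta'x/|x|$, with $\delta'$ so small that $\Lambda(y)\le\delta\delta'N/2$. Then $\psi_y(x)$ and $\tilde p(x)$ are both $O(e^{-cN})$. Thus $\|\tilde p-\psi_0\|_\infty\le Ce^{-cN}$.

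By (5.1), the same estimate holds with $\psi_0$ replaced by
$$\psi_\Lambda(x)=(2\pi)^{-d}\int\chi(t/r_1)e^{\Lambda(it)-it\cdot x}dt.$$
Integration by parts gives $|\psi_\Lambda(x)|\le CN^{d+1}|x|^{-d-1}$. So (5.2) yields $\|\tilde p-\psi_\Lambda\|_1\le Ce^{-cN}$. Since $\int\psi_\Lambda=1$, we obtain $\int\tilde p=1+O(e^{-cN})$ and
$$\|p_\Lambda-\psi_\Lambda\|_1+\|p_\Lambda-\psi_\Lambda\|_\infty\le Ce^{-cN}.\tag{5.3}$$
This completes item 1 and proves item 2.

The Fourier transforms of $\psi_{\Lambda_1}*\psi_{\Lambda_2}$ and $\psi_{\Lambda_1+\Lambda_2}$ differ only on $r_1\le|t|\le2r_1$, where both are $O(e^{-cN})$. With (5.3), this gives item 3 in the uniform norm. Then (5.2) gives it in $L^1$. ∎

The value of $\tau$ will be fixed in the proof of Proposition 5.3.

### 5.2. Coupling with independent blocks

Fix $a\in\mathbb T$ and $m\ge N_0$. Put $t_i=a+im$, $\Lambda_i=\Lambda_{t_i,t_{i+1}}$ and $p_i=p_{\Lambda_i}$.

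**Proposition 5.2.** *For every $M\ge1$, there are independent vectors $\xi_1,\dots,\xi_M$ with densities $p_1,\dots,p_M$, jointly independent of $\mathcal F_a$, such that*
$$\mathbb P\Big(\max_{j\le M}\Big|S_{a,t_j}-\sum_{i\le j}\xi_i\Big|>Cm\Big)\le CMe^{-cm}.$$

*Proof.* Let $\Xi\sim\mathcal N(0,m\,\mathrm{Id})$ be independent of the filtration. Given $\mathcal F_{t_{i-1}}$, let $\alpha_i$ be the conditional density of $\Xi+S_{t_{i-1},t_{i+1}}$, and let $\beta_i$ be that of $\Xi+S_{t_{i-1},t_i}$.

The Fourier transform of $\alpha_i-p_i*\beta_i$ at $t$ is
$$e^{-m|t|^2/2}\big(\varphi_{t_{i-1},t_{i+1}}-\hat p_i\,\varphi_{t_{i-1},t_i}\big),$$
where the $\varphi$'s are evaluated at $\sqrt{-1}\,t$, and $\hat p_i$ is the characteristic function of $p_i$ at $t$. For $|t|\le r_1$, the bracket has expected modulus at most $Ce^{-cm}$, by Lemma 2.1(3) and Lemma 5.1(2). For $|t|>r_1$, its modulus is at most $2$. Fourier inversion gives $\mathbb E\|\alpha_i-p_i*\beta_i\|_\infty\le Ce^{-cm}$. Both densities have expected first absolute moment at most $Cm$. By (5.2),
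$$\mathbb E\|\alpha_i-p_i*\beta_i\|_1\le Ce^{-cm}.\tag{5.4}$$

We construct carries $\Gamma_M,\dots,\Gamma_0$ backwards in time, keeping two properties:

- **(I$_i$)** Given $\mathcal F_{t_i}$, the carry $\Gamma_i$ has the conditional law of $\Xi+S_{t_i,t_{i+1}}$.
- **(II$_i$)** The vector $(\xi_{i+1},\dots,\xi_M)$ has law $p_{i+1}\otimes\dots\otimes p_M$ and is independent of $\mathcal F_{t_i}\vee\sigma(\Gamma_i)$.

Start with $\Gamma_M=\Xi+S_{t_M,t_{M+1}}$. Suppose that both properties hold at step $i\ge1$, and put
$$W_i=S_{t_{i-1},t_i}+\Gamma_i.$$
By (I$_i$) and the tower property, $W_i$ has conditional density $\alpha_i$ given $\mathcal F_{t_{i-1}}$.

Use a conditional maximal coupling to draw $W_i'$ with conditional density $p_i*\beta_i$. Then draw $(\xi_i,\Gamma_{i-1})$ from the law $p_i\otimes\beta_i$ conditioned on the sum of the two components being $W_i'$. These draws use only $\mathcal F_{t_{i-1}}$, $W_i$ and fresh auxiliary variables.

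Given $\mathcal F_{t_{i-1}}$, the new pair has law $p_i\otimes\beta_i$. Since $p_i$ is deterministic, $\xi_i$ is independent of $\mathcal F_{t_{i-1}}\vee\sigma(\Gamma_{i-1})$. Since $W_i$ is measurable with respect to $\mathcal F_{t_i}\vee\sigma(\Gamma_i)$, property (II$_i$) shows that $(\xi_{i+1},\dots,\xi_M)$ is independent of $\mathcal F_{t_{i-1}}\vee\sigma(\xi_i,\Gamma_{i-1})$. This proves (I$_{i-1}$) and (II$_{i-1}$).

By (5.4), outside an event of probability $CMe^{-cm}$, we have $W_i=W_i'$ for every $i$. Then $S_{t_{i-1},t_i}+\Gamma_i=\xi_i+\Gamma_{i-1}$, and hence
$$S_{a,t_j}-\sum_{i\le j}\xi_i=\Gamma_0-\Gamma_j.$$
Finally, (I$_j$) and Lemma 2.1(1) give $\mathbb P(|\Gamma_j|>Cm)\le Ce^{-m}$. Property (II$_0$) is the required independence. ∎

### 5.3. Coupling the blocks with Gaussian vectors

Let $(\eta(t))_{t\in\mathbb R}$ be a stationary solution of $d\eta=-\eta\,dt+\sqrt2\,dB$ in $\mathbb R^d$. Put
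$$R=1+|\eta(0)|^2+\int_0^\infty e^{-t/2}|\eta(-t)|^2dt.$$
By Jensen's inequality, $\mathbb Ee^{cR}<\infty$ for some $c>0$.

**Lemma 5.2.** *Let $g\in\mathcal C^2(\mathbb R^d)$ satisfy $\|\nabla^2g\|\le1/2$. There is a measurable function $U$ of $(g,\eta)$, with density proportional to $e^{-|u|^2/2-g(u)}$, such that*
$$|U-\eta(0)|\le\int_0^\infty e^{-t/2}|\nabla g(\eta(-t))|\,dt.$$

*Proof.* Solve $D'=-D-\nabla g(\eta+D)$ on $[-T,0]$, with $D(-T)=0$. Since $\nabla g$ is $\frac12$-Lipschitz, $|D|'\le-|D|/2+|\nabla g(\eta)|$. This gives the stated bound for $D(0)$.

The process $\eta+D$ solves the Langevin equation $dU=-(U+\nabla g(U))dt+\sqrt2\,dB$, whose invariant law is the target law. Two solutions driven by the same $B$ approach each other at rate $e^{-t/2}$. Hence $\eta(0)+D(0)$ converges almost surely as $T\to\infty$. Comparison with a solution started from the invariant law identifies the law of the limit. ∎

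**Proposition 5.3.** *Let $M=2^J$, and let $\xi_i$ be independent with densities $p_i$, $1\le i\le M$. From these vectors and auxiliary variables, one can construct independent vectors $G_i\sim\mathcal N(0,\nabla^2\Lambda_i(0))$ such that*
$$\mathbb P\Big(\max_{j\le M}\Big|\sum_{i\le j}(\xi_i-G_i)\Big|>C(J+m)\Big)\le CMe^{-cm}.$$

*Proof.* For a dyadic interval $I\subset\{1,\dots,M\}$, let $\Lambda_I=\sum_{i\in I}\Lambda_i$. This function is admissible of order $N_I=m|I|$. Write $v_I,p_I,h_I$ for the associated objects of Lemma 5.1.

Attach an independent copy $(\eta_I,R_I)$ of $(\eta,R)$ to each interval that is not a singleton. Use one more copy $(\eta_*,R_*)$ for the initial step. We construct vectors $T_I$ and $G_I$ from the root downwards. Below, $C_0$ denotes constants that do not depend on $\tau$.

**The root.** For the root $I$, apply Lemma 5.2 to $g(u)=h_I(v_I^{1/2}u)$ and $\eta_*$. Set $T_I=v_I^{1/2}U$ and $G_I=v_I^{1/2}\eta_*(0)$. Then $T_I$ has density $p_I$. By Lemma 5.1(1),
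$$|\nabla g(u)|\le CN_I^{-1/2}(1+|u|^2),\qquad|\nabla g(u)|\le C+C_0\tau|u|.$$
Therefore
$$|T_I-G_I|\le CR_*,\qquad|v_I^{-1/2}T_I|^2\le CR_*.\tag{5.5}$$

**Splitting an interval.** Let $I$ have left and right halves $I'$ and $I''$, and put $w=(v_{I'}^{-1}+v_{I''}^{-1})^{-1}$. Given $T_I=s$, we want $T_{I'}$ to have density proportional to $p_{I'}(y)p_{I''}(s-y)$.

Write $y=v_{I'}v_I^{-1}s+w^{1/2}u$. In the variable $u$, this density is proportional to $e^{-|u|^2/2-g(u)}$, where $g(u)=h_{I'}(y)+h_{I''}(s-y)$. Put $u_I=|v_I^{-1/2}T_I|$. All the covariance matrices involved lie between $cN_I\mathrm{Id}$ and $CN_I\mathrm{Id}$. So Lemma 5.1(1) gives $\|\nabla^2g\|\le C_0\tau$ and
$$|\nabla g(u)|\le CN_I^{-1/2}(1+u_I^2+|u|^2),\qquad|\nabla g(u)|\le C+C_0\tau(u_I+|u|).$$

Apply Lemma 5.2 with $\eta_I$, and set
$$T_{I'}=v_{I'}v_I^{-1}T_I+w^{1/2}U,\qquad G_{I'}=v_{I'}v_I^{-1}G_I+w^{1/2}\eta_I(0).$$
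Complete the splitting by $T_{I''}=T_I-T_{I'}$ and $G_{I''}=G_I-G_{I'}$. The error $e_I=w^{1/2}(U-\eta_I(0))$ satisfies
$$|e_I|\le C(u_I^2+R_I),\qquad|e_I|\le\sqrt{N_I}\,\big(C_0\tau u_I+C\sqrt{R_I}\big).\tag{5.6}$$

**The laws.** The Gaussian splitting is exact, so the leaves $G_i$ are independent with the required covariances. The splitting of $T_I$ maps the law $p_{I'}*p_{I''}$ to $p_{I'}\otimes p_{I''}$. By Lemma 5.1(3) and induction over the levels, the law of the leaves $(T_i)$ is within $CMe^{-cm}$ of $\bigotimes_ip_i$ in total variation. We can therefore realize the construction, from $(\xi_i)$ and auxiliary variables, so that $(T_i)=(\xi_i)$ outside an event of that probability.

**Contraction along a branch.** There is $\alpha>0$, independent of $\tau$, such that $v_{I'},v_{I''}\ge\alpha v_I$. Since $v_{I'}+v_{I''}=v_I$, we have $\|v_{I'}^{1/2}v_I^{-1/2}\|\le\sqrt{1-\alpha}$, and likewise for $I''$. The second bound in (5.6) gives
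$$\max(u_{I'},u_{I''})\le(\sqrt{1-\alpha}+C_0\tau)u_I+C\sqrt{R_I}.$$
We now fix $\tau$ so small that $C_0\tau\le1/2$ and $\beta:=\sqrt{1-\alpha}+C_0\tau<1$. Then $\max(u_{I'}^2,u_{I''}^2)\le\beta u_I^2+CR_I$. Summing along the branch of a leaf $j$ and using (5.5), we get
$$\sum_{I\ni j}u_I^2\le C\Big(R_*+\sum_{I\ni j}R_I\Big).\tag{5.7}$$
Here and below, the sums run over the $J$ dyadic intervals that contain $j$ and are not singletons.

**The partial sums.** Put $D_I=T_I-G_I$. Then
$$D_{I'}=v_{I'}v_I^{-1}D_I+e_I,\qquad D_{I''}=v_{I''}v_I^{-1}D_I-e_I.$$
Let $v_{I,j}=\sum_{i\in I,\,i\le j}v_i$. Induction from the leaves shows that
$$\sum_{i\le j}D_i=v_{\mathrm{root},j}\,v_{\mathrm{root}}^{-1}D_{\mathrm{root}}+\sum_{I\ni j}A_{I,j}e_I,$$
where $A_{I,j}=v_{I',j}v_{I'}^{-1}$ if $j\in I'$, and $A_{I,j}=\mathrm{Id}-v_{I'',j}v_{I''}^{-1}$ if $j\in I''$. All these matrices have norm at most $C$. By (5.5)–(5.7),
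$$\Big|\sum_{i\le j}D_i\Big|\le C\Big(R_*+\sum_{I\ni j}R_I\Big).$$
The right side involves $J+1$ independent copies of $R$. It exceeds $C(J+m)$ with probability at most $e^{-m}$. A union bound over $j$ ends the proof. ∎

## 6. Proofs for Sections 2 and 3

*Proof of Lemma 2.1.* By the Schwarz lemma, $|\lambda_k(z)|$ and $|z\cdot\mu_k|$ are at most $K|z|/r$. Choose $r'<r$ so that both are at most $\kappa/4$ for $|z|\le r'$. Centring multiplies the error in (F) by at most $e^{\kappa(b-a+1)/4}$, which proves the last assertion.

For $a\le b\le b'$ and $|z|\le r'$, telescoping gives
$$\mathbb E\big|e^{-\Lambda_{a,b'}}\varphi_{a,b'}-e^{-\Lambda_{a,b}}\varphi_{a,b}\big|\le\sum_{j\ge b}Ke^{\kappa(j+1-a)/4-\kappa(j-a)}\le Ce^{-3\kappa(b-a)/4}.$$
Taking $b=a+m$ and $b'=a+2m$, and multiplying by $|e^{\Lambda_{a,b'}}|\le e^{\kappa m/2}$, gives item 3.

Taking $b=a$ gives $\mathbb Ee^{z\cdot S_{a,b'}}=e^{\Lambda_{a,b'}(z)}(1+\varrho(z))$, where $\varrho$ is holomorphic, $\varrho(0)=0$ and $|\varrho|\le C$. Real values of $z$ along the coordinate axes give item 1. Cauchy's estimates for $\varrho$ give item 2. ∎

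*Proof of Theorem 3.1.* By Lemma 2.1, we may assume that $\mu_k=0$ and omit $\mathbb ES_{a,b}=O(1)$. Let $m=N_0+\lceil A(\log n+x)\rceil$, with $A$ a large constant. Let $M=2^J$ be the least power of two that is at least $n$. Propositions 5.2 and 5.3 give independent Gaussian vectors $G_i$, jointly independent of $\mathcal F_a$, such that
$$\mathbb P\Big(\max_{j\le M}\Big|S_{a,t_j}-\sum_{i\le j}G_i\Big|>Cm\Big)\le CMe^{-cm}.$$

Using further auxiliary variables, draw independent $Z_k\sim\mathcal N(0,H_k)$, $k>a$, whose sum over $(t_i,t_{i+1}]$ is $G_i$ for $1\le i\le M$. For $t_j\le b<t_{j+1}$ with $b\le a+n$,
$$S_{a,b}-\sum_{a<k\le b}Z_k=\Big(S_{a,t_j}-\sum_{i\le j}G_i\Big)+S_{t_j,b}-\sum_{a<k\le t_1}Z_k+\sum_{b<k\le t_{j+1}}Z_k.$$
Each of the last three terms has at most $m$ summands. By Lemma 2.1(1) and Gaussian tail bounds, each exceeds $Cm$ with probability at most $Ce^{-m}$. The total exceptional probability is at most $Cne^{-cm}$, which is below $e^{-x}$ when $A$ is large. Also $m\le C(\log n+x)$.

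Finally, redraw $(Z_k)_{a<k\le a+n}$ from its conditional law given $\mathcal F_{a+n}$, using one new auxiliary variable. This preserves its joint law with $\mathcal F_{a+n}$. It therefore preserves both the bound and the independence from $\mathcal F_a$. ∎

*Proof of Theorem 3.2.* Put $n_0=0$ and $n_j=2^{2^j}$ for $j\ge1$. Apply Theorem 3.1 on each interval $(n_{j-1},n_j]$, with $x=2^j$ and a separate auxiliary variable.

The $j$th Gaussian family is independent of the $\sigma$-field generated by $\mathcal F_{n_{j-1}}$ and the earlier auxiliary variables. All earlier families are measurable with respect to that $\sigma$-field. Hence the families are independent.

By the Borel–Cantelli lemma, the maximal error on the $j$th interval is almost surely at most $C2^j$ for all large $j$. For $n_{j-1}<n\le n_j$, the total error is then at most a finite random constant plus $C\sum_{i\le j}2^i\le C'\log n$.

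For backward sums, use the intervals $(-n_j,-n_{j-1}]$. Any finite collection of the Gaussian families is independent, by the same argument taken in increasing time. A sum starting from the right end of an interval is a difference of two sums starting from its left end, so the errors are at most doubled. ∎

## 7. Proofs for Section 4

*Proof of Proposition 4.1.* By the Markov property, $\varphi_{a,b}(z)=(P_{a+1,z}\cdots P_{b,z}1)(\zeta_a)$.

**The stationary case.** Assumption (G) makes $1$ a simple eigenvalue of $P_0$, with the rest of the spectrum in $\{|w|\le e^{-\kappa}\}$. Analytic perturbation theory [15] gives, for small $z$, a holomorphic eigenvalue $e^{\lambda(z)}$ and a rank one projection $\Pi_z$ onto its eigenspace with
$$\|P_z^j-e^{j\lambda(z)}\Pi_z\|\le Ce^{-cj}.$$
Hence $\|P_z^{j+1}1-e^{\lambda(z)}P_z^j1\|\le Ce^{-cj}$, which is (F). The function $\lambda$ is real for real $z$, since $e^{\lambda(z)}$ is the limit of $\mathbb Ee^{z\cdot S_{0,j+1}}/\mathbb Ee^{z\cdot S_{0,j}}$.

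**The case $\mathbb T=\mathbb N$.** Write $\pi_kh=\mathbb Eh(\zeta_k)$ and $q=e^{-\kappa/2}$. Define the seminorms
$$[h]_k=\max_{0\le a\le k}q^{a-k}\|P_{a+1,0}\cdots P_{k,0}h-\pi_kh\|.$$
They satisfy
$$\|h-\pi_kh\|\le[h]_k\le K\|h\|,\qquad[P_{k,0}h]_{k-1}\le q[h]_k.$$
Cauchy's estimate gives $\|P_{k,z}-P_{k,0}\|\le C|z|$ for small $z$.

Define linear functionals by $\ell_0=\pi_0$ and
$$\omega_k=\ell_{k-1}P_{k,z}1,\qquad\ell_k=\omega_k^{-1}\ell_{k-1}P_{k,z}.$$
We claim that $|\ell_kh-\pi_kh|\le[h]_k$ for all $k$, if $|z|$ is small. If this holds at $k-1$, then
$$|\ell_{k-1}P_{k,z}h-\pi_kh|\le q[h]_k+C|z|\,\|h\|.$$
Taking $h=1$ gives $\omega_k=1+O(|z|)$. Applying the inequality to $h-\pi_kh$ gives
$$|\ell_kh-\pi_kh|\le\frac{q+C|z|}{1-C|z|}[h]_k\le[h]_k.$$
This proves the claim.

If $\ell_kh=0$, the claim gives $\|h\|\le C[h]_k$. Moreover $\ell_{k-1}P_{k,z}h=0$ and $[P_{k,z}h]_{k-1}\le(q+C|z|)[h]_k$. Apply this repeatedly to $h=P_{b+1,z}1-\omega_{b+1}$, for which $\ell_bh=0$. We obtain (F) with $\lambda_k=\log\omega_k$. Since $\omega_1\cdots\omega_k=\mathbb Ee^{z\cdot S_{0,k}}$, the formula for $H_k$ follows. ∎

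*Proof of Corollary 4.1.* Extend the process beyond time $n$ with the parameter $\theta^*(1)$. Put $\zeta_t=(Y_t,Y_{t-1},\dots)$ and $u_t=\min(t/n,1)$.

**Contraction.** Increase each $b_j$ by a small multiple of $q_0^j$, keeping $\sum_jb_j<1$. Choose $q\in(q_0,1)$ with $\sum_jb_jq^{-j}\le1$, and put
$$\gamma_j=\sum_{i\ge j}b_iq^{j-i-1},\qquad\Delta(x,y)=\sum_j\gamma_j|x_j-y_j|.$$
Then $\gamma_j\asymp q_0^j$, $\gamma_1\le1$ and $b_j+\gamma_{j+1}=q\gamma_j$. Couple two chains started from $x$ and $y$ by giving them the same innovations, as in [1]. With $V(x)=1+\Delta(x,0)$, Assumption (A) gives, after $t$ steps,
$$\mathbb E\Delta(\zeta^x,\zeta^y)\le q^t\Delta(x,y),\qquad\mathbb EV(\zeta^x)\le C+q^tV(x).\tag{7.1}$$

**Verification of (G).** We use a weight of the type introduced in [12]:
$$D(x,y)^2=\big(1\wedge\Delta(x,y)\big)\big(V(x)+V(y)\big),\qquad\|h\|=|h(0)|+\sup_{x\ne y}\frac{|h(x)-h(y)|}{D(x,y)}.$$
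Let $\mathcal B$ be the space of functions of finite norm. Since $|h|\le C\|h\|\sqrt V$, item 1 of (G) holds. The same inequality shows that multiplication by a bounded Lipschitz function is a bounded operator on $\mathcal B$.

By Cauchy–Schwarz and (7.1), after $t$ steps,
$$\big(\mathbb ED(\zeta^x,\zeta^y)\big)^2\le\big(1\wedge q^t\Delta(x,y)\big)\big(C+q^tV(x)+q^tV(y)\big)\le Cq^tD(x,y)^2.$$
For the last inequality when $\Delta(x,y)>1$, use $\Delta(x,y)\le V(x)+V(y)$. As $\sup_t\mathbb EV(\zeta_t)\le C$, items 2 and 3 of (G) follow, uniformly in $n$. The same argument covers the stationary versions, and so proves the last assertion of the corollary.

**The covariances.** Fix $k$. Drive the process and its stationary version $\widetilde\zeta$ at $u_k$ by the same innovations. For $1\le t\le k$, the quantity $\delta_t=\mathbb E\Delta(\zeta_t,\widetilde\zeta_t)$ satisfies
$$\delta_t\le q\delta_{t-1}+C|u_t-u_k|^\rho,\qquad\delta_0\le C.$$
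Hence $\delta_{k-l}\le Cq^{k-l}+Cn^{-\rho}(1+l)$. By (7.1) and the boundedness of $f$, covariances at lag $l$ are $O(q^l)$ for both processes. Thus
$$\big\|\operatorname{Cov}(X_k,X_{k-l})-\operatorname{Cov}(\widetilde X_k,\widetilde X_{k-l})\big\|\le C\min\big(q^l,\ q^{k-l}+n^{-\rho}(1+l)\big).$$
Summing over $l$ and using Proposition 4.1, we get
$$\|H_k-\Sigma(u_k)\|\le C\big(q^{k/2}+n^{-\rho}\log^2n\big).\tag{7.2}$$

Bounded values of $n$ are handled by enlarging $C$. For large $n$, (7.2) gives $H_k\ge\frac12\sigma^2\mathrm{Id}$ for all $k$ beyond a fixed $k_0$. For $k\le k_0$, replace $\lambda_k(z)$ by $\frac12z\cdot\Sigma(u_k)z$. This only changes the constant $K$ in (F), and (ND) now holds.

Apply Theorem 3.1 with $x+\log2$, and put $Z'_k=H_k^{-1/2}Z_k$. The square root is Lipschitz on matrices bounded below by $\frac12\sigma^2\mathrm{Id}$. By (7.2) and $\rho>1/2$, the Gaussian martingale
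$$\sum_{t\le k}\big(H_t^{1/2}-\Sigma(u_t)^{1/2}\big)Z'_t,\qquad k\le n,$$
has total variance at most $C$. Its maximum exceeds $C(1+x)$ with probability at most $e^{-x}/2$. ∎

*Proof of Corollary 4.2.* Let $(\zeta_k)_{k\in\mathbb Z}$ be the natural extension of the system, indexed so that $\zeta_{k-1}=T\zeta_k$. It is a stationary Markov chain with transition operator $\mathcal L$. With $X_k=f(\zeta_k)$, we have $P_{k,z}=\mathcal L(e^{z\cdot f}\,\cdot)$, so (G) holds. Moreover $S_{-n,0}=\sum_{j<n}f(T^j\zeta_0)$. Apply Proposition 4.1 and the backward statement of Theorem 3.2, and interpolate the Gaussian walk by independent Brownian bridges. ∎
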